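\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\title{Inapproximability Results on DPLL and Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Liberatore proved that recognizing an optimal branching variable for
DPLL is $\Delta^p_2[\log n]$-hard. We show that even a small
improvement over exhaustive search is PSPACE-hard to guarantee. There
is a constant $c>0$ such that, for every $0<\eps<1$, it is
PSPACE-complete to tell whether an unsatisfiable 3-CNF with $n$
variables and $O(n)$ clauses has a search tree of size $2^{n^\eps}$ or
requires size $2^{cn}$. For every $\eta>0$, the second bound can be
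raised to $2^{(1-\eta)n}$ with clauses of a larger constant width. Any
branching rule that stays below this size on the formulae having trees
of size $2^{n^\eps}$ is PSPACE-hard under randomized reductions. Both
gaps are PSPACE-hard for regular resolution. For general resolution
the first gap is EXP-complete, and hence provably intractable.
\end{abstract}

\section{Introduction}

The DPLL procedure decides satisfiability by repeatedly splitting a
formula on a variable. It does not prescribe which variable, and its
running time can change exponentially with this choice.
Liberatore~\cite{Lib00,Lib06} showed that recognizing an optimal
choice is $\Delta^p_2[\log n]$-hard, and
$\mathrm{NP}^{\mathrm{PP}}$-hard when only some variables may be used
for branching. A solver, however, does not need to be optimal. It
would already be useful to have a rule that does noticeably better
than the $2^n$ steps of exhaustive search whenever a very small search
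tree exists. We prove that this is as hard as being optimal. For every
$\eta>0$ there is a $k$ such that any rule that builds trees of size
at most $2^{(1-\eta)n}$, on the $k$-CNFs having trees of size
$2^{n^\eps}$, is PSPACE-hard under randomized reductions. An optimal
rule is computable in polynomial space. We also show that, in a single
step, it is PSPACE-hard to avoid the factor of two that is the most a
backtracking choice can lose.

The companion problem is to estimate the size of the optimal tree. The
exact version was proved coNP-hard in~\cite{Lib06}, and
$\Delta^p_2[\log n]$-hard under a conjecture. We prove that it is
PSPACE-complete to separate size $2^{n^\eps}$ from size $2^{cn}$ for
3-CNFs with $O(n)$ clauses, and from size $2^{(1-\eta)n}$ for
$k$-CNFs with $O(n)$ clauses. This is essentially the whole range. No
formula needs size above $2^n$, and $n^\eps$ cannot be lowered to
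$n^{o(1)}$ unless PSPACE has subexponential algorithms. For general
resolution, separating $2^{n^\eps}$ from $2^{cn}$ is EXP-complete.

Most earlier work on approximating proof size concerns proofs of
polynomial length, and the related question of automatizability
\cite{ABMP01,AM20,dR21}. The closest result is that of Atserias and
M\"uller~\cite{AM20}: it is NP-hard to separate polynomial resolution
size from size $2^{n^{\Omega(1)}}$. We borrow their idea of a formula
which claims that an exponentially large object fits in a small space.
Our main new step is Lemma~\ref{waivers}. It replaces variables over
an exponentially large domain by variables over a constant domain,
while losing only a constant factor in the ratio between hardness and
number of variables.

Section~\ref{prelim} fixes the definitions and collects the tools.
Section~\ref{dpll} treats tree size and single choices, and
Section~\ref{rules} treats the larger gap and branching rules.
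Resolution is the subject of Section~\ref{resolution}.
Section~\ref{conclusions} compares the results with the literature and
lists open problems.

\section{Preliminaries}
\label{prelim}

A formula is a set of non-tautological clauses, and $n$ denotes its
number of variables. A $k$-CNF has at most $k$ literals per clause. A
family of formulae is \emph{sparse} if every variable occurs in a
bounded number of clauses. A \emph{restriction} $F|\alpha$ is obtained
by substituting a partial assignment $\alpha$ in $F$ and simplifying.
For a literal $l$, the formula $l\vee F$ has $l$ added to every
clause. Throughout, $\eps$ and $\eta$ are constants in $(0,1)$.
Reductions are deterministic and run in polynomial time unless stated
otherwise. We describe them only on sufficiently long inputs.

\subsection{Search Trees and Branching Rules}

A \emph{backtracking tree} of $F$ is a binary tree that queries a
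variable at each internal node, never twice on a path, so that the
assignment at each leaf falsifies a clause. Its \emph{size} is its
number of leaves, one more than the number of nodes counted
in~\cite{Lib06}. The minimum size is denoted by $L(F)$. Restricting a
tree shows that $L(F|\alpha)\le L(F)$. If $F$ and $H$ are
unsatisfiable and share no variable, then \cite[Lemma~3]{Lib06}
\begin{equation}
\label{union}
L(F\cup H)=\min(L(F),L(H)).
\end{equation}

DPLL simplifies the current formula before branching. As long as
possible, it makes true a literal that forms a unit clause, or a
\emph{monotone} literal, one whose negation does not occur. It stops
if the empty clause appears, and otherwise branches on a remaining
variable. A \emph{DPLL tree} records only the branching steps. A
\emph{branching rule} is a function that selects the variable, given
the input formula and the current path.

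\begin{lemma}
\label{expand}
An unsatisfiable formula $F$ has a DPLL tree of size at most $L(F)$.
Every DPLL tree of size $S$ expands into a backtracking tree of size
at most $(n+1)S$. If the DPLL tree is built by a rule $R$, any path of
its expansion can be followed in polynomial time with oracle $R$.
\end{lemma}

\begin{proof}
The simplified formula is a restriction of $F$, so its optimal
backtracking size is at most $L(F)$. Branch on the root of one of its
optimal trees, and use induction. For the expansion, replace each unit
propagation by a query, one child of which is a leaf. Omit the
monotone steps, since they only delete clauses. Each of the $S$ paths
acquires at most $n$ new leaves. This can be done while running DPLL
along one path.
\end{proof}

\subsection{Resolution}

Resolution derives $A\vee B$ from $A\vee x$ and $B\vee\neg x$; the
variable $x$ is the \emph{pivot}. A refutation is a derivation of the
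empty clause. Its \emph{size} is its number of clauses, and its
\emph{width} is the largest number of literals in one of them. It is
\emph{regular} if no pivot is repeated along a path. We use three
standard facts.

\begin{enumerate}
\item[(R1)] A backtracking tree of size $S$ yields a regular
refutation of size less than $2S$.
\item[(R2)] If a set of clauses implies a clause, then a subclause of
it can be derived from the set.
\item[(R3)] A 3-CNF with a refutation of size $S$ has one of width
$3+O(\sqrt{n\log S})$ \cite{BW01}.
\end{enumerate}

\subsection{Approximation of What?}

For backtracking and for DPLL, we consider the following promise
problem.

\begin{description}
\item[\textsc{Name:}] Gap tree size, $\mathrm{GTS}(f,g)$
\item[\textsc{Instance:}] An unsatisfiable formula whose optimal tree
size is either at most $f(n)$ or at least $g(n)$;
\item[\textsc{Question:}] Does the first case hold?
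\end{description}

The problem $\mathrm{GRS}(f,g)$ is defined in the same way from the
size of resolution refutations. Optimal tree sizes can be computed by
a recursion of depth $n$, so GTS is in PSPACE, and an optimal
branching rule is computable in polynomial space.

The \emph{loss} of a variable $x$ is the size of the smallest tree
with root $x$, divided by the size of an optimal tree. Optimal
variables have loss~1. For backtracking the loss never exceeds~2,
because $L(F|x{=}0)+L(F|x{=}1)\le 2L(F)$.

\subsection{Adversaries}

A \emph{system} consists of variables with finite domains and of
constraints. Each constraint depends on a set of variables called its
\emph{scope}. A formula is a system whose constraints are its clauses.
The next definition is an algorithmic form of the game that
characterizes resolution width~\cite{AD08}.

\begin{definition}
An \emph{adversary of capacity $w$} for a system is a procedure that
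maintains a total assignment and a set $Q$ of \emph{held} variables,
initially empty. It serves two kinds of requests.
\begin{enumerate}
\item \emph{Release} $x$, where $x\in Q$: it removes $x$ from $Q$.
\item \emph{Hold} $x$, where $x\notin Q$ and $|Q|<w$: it may change
any values outside $Q$, including that of $x$, and then adds $x$ to
$Q$.
\end{enumerate}
After each request, every constraint whose scope is contained in $Q$
must be satisfied. The adversary may instead \emph{resign}, which ends
the interaction.
\end{definition}

We will \emph{derive} adversaries from other adversaries. This means
that the new one uses the old one as a subroutine, does a polynomial
amount of further work per request, and resigns only when the old one
does.

\begin{lemma}
\label{walk}
If a formula has an adversary of capacity $w$ that never resigns, all
its refutations have width at least $w$.
\end{lemma}

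\begin{proof}
Walk from the empty clause towards the initial clauses, holding
exactly the variables of the current clause, with values that falsify
it. While this clause has fewer than $w$ literals, hold the pivot,
move to the falsified premise, and release the variables it does not
contain. The walk cannot reach an initial clause, so it ends at a
clause with exactly $w$ literals.
\end{proof}

\subsection{Expanders and Local Tests}

We write $\Gamma(S)$ for the set of neighbors of $S$ in a graph.

\begin{lemma}[\cite{CRVW02}]
\label{lossless}
For every $\beta\in(0,1]$ there are constants $D\ge8$, $\Delta$ and
$\rho>0$ with the following property. For every large power of two
$T$, one can build in time polynomial in $T$ a bipartite graph with
$T$ left vertices of degree at most $D$, and at most $\beta T$ right
vertices of degree at most $\Delta$, in which
$|\Gamma(S)|\ge\frac78D|S|$ for every set $S$ of at most
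$r=\lfloor\rho T\rfloor$ left vertices.
\end{lemma}

The conditions $D\ge8$ and on the right degree are added to the usual
statement as follows. Start with at most $\beta T/16$ right vertices,
take eight copies of the right side, and split the right vertices into
pieces of degree at most $\lceil 2D/\beta\rceil$. Splitting adds at
most $\beta T/2$ vertices and shrinks no neighborhood.

In such a graph, let $\Gamma^+(u)$ consist of $\Gamma(u)$ and at most
one further right vertex. For a set $B$ of right vertices, the
\emph{closure} $\cl(B)$ is the least set $Z$ of left vertices such
that every left vertex outside $Z$ has more than $D/2$ neighbors
outside $B\cup\Gamma^+(Z)$. Closures of this kind are common in proof
complexity~\cite{AHI05}, and maintaining matchings in expanders under
insertions and deletions goes back to~\cite{FFP88}.

\begin{lemma}
\label{closure}
Assume that $r\ge2$.
\begin{enumerate}
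\item[(a)] The closure exists, is monotone in $B$, is computable in
polynomial time, and contains every $u$ with $\Gamma(u)\subseteq B$.
\item[(b)] If $|B|\le r$, then $|\cl(B)|\le|B|/2$.
\item[(c)] If $S$ is a set of at most $r$ left vertices outside
$\cl(B)$, one can choose in polynomial time two neighbors for each of
them, all distinct and all outside $B\cup\Gamma^+(\cl(B))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $Z=\emptyset$ and add violating vertices one at a time.
Every added vertex belongs to every set that satisfies the defining
condition for $B$ or for a superset of $B$. This gives~(a).

At any stage with $|Z|\le r$,
\[
\tfrac78D|Z|\le|B\cup\Gamma^+(Z)|\le|B|+(D/2+1)|Z|.
\]
As $D\ge8$, we get $|Z|\le|B|/2\le r-1$. The next stage therefore also
has $|Z|\le r$, and (b) follows by induction.

Each vertex of $S$ has fewer than $D/2$ neighbors in
$B\cup\Gamma^+(\cl(B))$. Hence every $S'\subseteq S$ has at least
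$\frac38D|S'|\ge2|S'|$ neighbors outside this set, and Hall's theorem
gives~(c).
\end{proof}

Our second tool is the theorem on assignment testers, also called PCPs
of proximity~\cite{BGHSV06,DR06,Din07}. For every $\delta>0$ there are
constants $q$ and $\kappa>0$, and a polynomial-time algorithm that
turns a circuit into a list of tests. Each test reads at most $q$ bits
among the inputs of the circuit and some auxiliary bits. From an
accepted input, one can compute in polynomial time auxiliary bits that
pass all tests. If an input differs from every accepted input in at
least a fraction $\delta$ of its positions, then at least a fraction
$\kappa$ of the tests fail, whatever the auxiliary bits are.

We combine this theorem with a code, as in~\cite{Din07}, and with the
degree reduction of~\cite{PY91}. A system has \emph{degree} $d$ if
every scope has at most $d$ variables and every variable is in at most
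$d$ scopes.

\begin{lemma}
\label{tests}
For every $d$ there are constants $K\ge1$ and $\gamma\in(0,1)$ with
the following property. Let a system of degree $d$ have domain
$\{0,1\}^m$ and constraints given by circuits of size at most $s$,
where $s\ge m$. In polynomial time one can construct an efficiently
computable code $E:\{0,1\}^m\to\{0,1\}^M$ with $s\le M\le s^{O(1)}$, a
\emph{block} of $M$ bits for each variable, and, for each constraint
$C$, at most $KM$ \emph{private bits} and exactly $T$ tests. Here $T$
is a power of two, $M\le T\le KM$, and:
\begin{enumerate}
\item[(a)] The tests of $C$ read only its private bits and the blocks
of its scope. Each test reads at most $K$ bits, and each bit is read
by at most $K$ tests in total.
\item[(b)] If the blocks encode values satisfying $C$, one can compute
in polynomial time private bits that pass all tests of $C$.
\item[(c)] If at most $\gamma M$ tests of $C$ fail, then decoding each
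block to a nearest codeword gives values satisfying $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_0$ be an explicit linear code of length $M_0=O(m)$ and constant
relative distance $\delta_0$. For each $C$, apply the tester with
$\delta=\delta_0/(4d)$ to a circuit that accepts exactly the
concatenated $E_0$-encodings of the tuples satisfying $C$. Let $M$ be
the least multiple of $M_0$ that is at least $s$ and at least the
length of every list of tests. Repeat each list until its length is
between $M$ and $2M$. Let $E$ consist of $M/M_0$ repetitions of $E_0$.

Fix $C$. Give each test its own copy of every bit it reads; these
copies are the private bits. The \emph{cloud} of a bit of the tester
consists of its copies and, if it is an input bit, of the $M/M_0$
block bits that repeat it. On each cloud put an explicit graph of
bounded degree in which every set $S$ of at most half the vertices has
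at least $|S|$ outgoing edges (see~\cite{Din07}). Add an equality test
for each edge, and pad with trivial tests to a common power of two.
Now (a) and (b) hold for a suitable $K$.

Let $\gamma<\min(\kappa,\delta_0/4)$, and suppose that at most
$\gamma M$ tests of $C$ fail. Give each bit of the tester the majority
value of its cloud. The number of minority bits is at most the number
of failed equalities. The majority values therefore fail at most
$\gamma M$ tests of the repeated list, a fraction below $\kappa$. So
the majority input is within distance $\delta dM_0=\delta_0M_0/4$ of
an accepted input. Each block is then within distance
$\delta_0M/4+\gamma M<\delta_0M/2$ of the corresponding codeword of
$E$, which proves~(c).
\end{proof}

Ties in decoding are broken in a fixed way, so that the decoded value
depends only on the block.

\section{DPLL and Backtracking}
\label{dpll}

We first turn an alternating computation into a system of constant
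degree over a large domain. We then shrink the domain, and finally
write the result as a 3-CNF.

A \emph{game} $\G$ has positions $\{0,1\}^m$ and an initial position
$p_0$. A circuit classifies each position as existential, universal,
accepting or rejecting, and gives two successors for each position of
the first two kinds. One rejecting position is denoted by $\bot$. The
\emph{rank} of a position is the least number of moves within which
the existential player can force an accepting position. A position is
\emph{winning} if its rank is finite.

By the characterizations of alternating time and space~\cite{CKS81},
for every language $A$ in EXP an input $z$ can be mapped in polynomial
time to a game in which $p_0$ is winning if and only if $z\in A$. If
$A$ is in PSPACE, we can also make the rank of a winning $p_0$
polynomial in $|z|$. We always start the game with $|z|$ \emph{dummy}
existential moves, whose only effect is to be recorded in the
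position.

A \emph{policy} chooses a successor for each universal position. If
$p_0$ is not winning, some policy keeps all plays away from the
winning positions. We call such a policy \emph{safe}.

Take the graph of Lemma~\ref{lossless} with $\beta=1$ and $N$ left
vertices. After adding isolated right vertices, identify both sides
with $\{1,\dots,N\}$, and let $\Gamma^+(v)=\Gamma(v)\cup\{v\}$.

\begin{definition}
The system $\Psi(\G,N)$ has a variable for each vertex $v$, whose
value is a position called the \emph{label} of $v$. It has a
constraint $C_v$ of scope $\Gamma^+(v)$ for each $v$. If $p$ is the
label of $v$, then $C_v$ requires that:
\begin{enumerate}
\item $p$ is not accepting, and $p=p_0$ if $v=1$;
\item if $p$ is existential, both its successors are labels in
$\Gamma(v)$;
\item if $p$ is universal, at least one of its successors is a label
in $\Gamma(v)$.
\end{enumerate}
\end{definition}

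The degree of this system is an absolute constant, and its constraints
have circuits whose size is bounded independently of $N$. It is
unsatisfiable whenever $N<2^{|z|}$, because the dummy moves require
$2^{|z|}$ distinct labels.

\begin{lemma}
\label{outer}
For every policy, $\Psi(\G,N)$ has an adversary of capacity
$\lfloor\rho N\rfloor-1$ that runs in polynomial time with calls to
the policy. It resigns only after generating an accepting position on
a play from $p_0$ that follows the policy.
\end{lemma}

\begin{proof}
Let $B=Q\cup\{1\}$. The adversary keeps the label $p_0$ on vertex~1.
Every other label is $\bot$ or a non-accepting position generated on a
play following the policy. The main invariant is that $C_v$ holds for
all $v\in\cl(B)$. By Lemma~\ref{closure}(a), this covers all
constraints whose scope is held.

Initially all labels but the first are $\bot$, and $\cl(\{1\})$ is
empty by Lemma~\ref{closure}(b). Releases preserve the invariant by
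monotonicity.

To hold $x$, let $S=\cl(B\cup\{x\})\setminus\cl(B)$. By
Lemma~\ref{closure}(b) and (c), each $v\in S$ can be given two
neighbors outside $B\cup\Gamma^+(\cl(B))$, all distinct. Call them the
\emph{children} of $v$. Only children will be relabeled, so the held
labels and the constraints of $\cl(B)$ are unaffected.

Each child has one parent, which may itself be a child. If the chain
of parents of a child enters a cycle, label that child $\bot$. Every
other chain ends at a vertex that is not a child, so the remaining
children can be labeled after their parents. If the parent has an
existential label, its children receive the two successors. If it has
a universal label, they receive $\bot$ and the successor chosen by the
policy. Otherwise they both receive $\bot$. Resign if an accepting
position is generated. If none is, $C_v$ now holds for every $v\in S$.
\end{proof}

Writing the labels in binary would multiply the number of variables by
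$m$, and we would have no matching gain in capacity. To obtain that
gain, we encode the labels by Lemma~\ref{tests} and allow a small
fraction of the tests to fail. The adversary can then postpone the
choice of a label until a constant fraction of the relevant variables
is held, treating its earlier answers as errors in the codeword.

\begin{definition}
Let $\Psi$ be a system as in Lemma~\ref{tests}. For each constraint
$C$, take a copy of the graph of Lemma~\ref{lossless} with
$\beta=\gamma/K$, whose left vertices are the $T$ tests of $C$. Each
non-isolated right vertex is a variable, called a \emph{waiver}, whose
value is one of its neighbors. The variables of the system $\Psi'$ are
the block bits, the private bits and the waivers. For each test
$\tau$, it has the constraint
\[
[\tau]:\qquad \tau\text{ passes, or some waiver in }\Gamma(\tau)
\text{ has value }\tau.
\]
Its scope consists of $\Gamma(\tau)$ and the bits read by $\tau$.
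\end{definition}

The degree and the domains of $\Psi'$ are bounded in terms of $d$
alone. We assume that the bound $s$, and hence $M$, exceeds a suitable
constant.

\begin{lemma}
\label{waivers}
If $[\tau]$ holds for every test $\tau$ of $C$, the decoded blocks
satisfy $C$. From an adversary of capacity $w$ for $\Psi$, one can
derive an adversary of capacity $\Omega(Mw)$ for $\Psi'$. The implied
constant depends only on $d$.
\end{lemma}

\begin{proof}
The constraint $C$ has at most $\beta T\le\gamma M$ waivers, and each
names one test. The first claim follows from Lemma~\ref{tests}(c).

For the second, take closures in the waiver graphs, with
$\Gamma^+=\Gamma$, and let $r=\Omega(M)$ be their expansion threshold.
Put
\[
\theta=\left\lfloor\frac{r}{K(d+1)(1+dK)}\right\rfloor,
\qquad e=(1+dK)\theta.
\]
Divide the variables of $\Psi'$ into groups. Each block is a group,
and the private bits and waivers of each $C$ form a group. A group is
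\emph{heavy} if more than $\theta$ of its variables are held, and
\emph{light} otherwise. We call $C$ heavy or light according to its
group. A variable of $\Psi$ is \emph{active} if its block is heavy or
if it is in the scope of a heavy constraint.

The old adversary will hold exactly the active variables; write $a(v)$
for its value of $v$. At most $d|Q|/\theta$ variables are active, so
we can allow capacity $\lfloor\theta w/d\rfloor$. Let $B_C$ be the set
of held waivers of $C$. We maintain two invariants.

\begin{enumerate}
\item[(I1)] The block of each active variable $v$ differs from
$E(a(v))$ in at most $e$ bits.
\item[(I2)] For every $C$, the constraint $[\tau]$ holds for all
$\tau\in\cl(B_C)$. If $C$ is heavy, it holds for all tests of $C$.
\end{enumerate}

By Lemma~\ref{closure}(a), (I2) covers every constraint whose scope is
held. Initially both invariants hold for any assignment, since
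$\cl(\emptyset)=\emptyset$. On a release, we release in $\Psi$ the
variables that cease to be active; the invariants only become weaker.
Now consider a request to hold $x$.

\emph{Case 1: the group of $x$ is already heavy, or remains light.}
Nothing needs to change unless $x$ is a waiver of a light $C$. In that
case, the set $\cl(B_C\cup\{x\})\setminus\cl(B_C)$ has at most $r$
tests. By Lemma~\ref{closure}(c), each of them can be named by its own
waiver outside $B_C\cup\Gamma(\cl(B_C))$. This changes no held
variable and does not affect the constraints of $\cl(B_C)$.

\emph{Case 2: the group of $x$ becomes heavy.} Here ``light'',
``heavy'', ``held'' and $B_C$ refer to the state before the request.
Call a block bit or private bit \emph{frozen} if it is held, or if it
is read by a test in $\cl(B_C)$ for some light $C$. By
Lemma~\ref{closure}(b), each such closure freezes at most $K\theta$
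bits.

Ask the old adversary to hold the newly active variables. If $v$ is
one of them, its block is light, and so are all constraints containing
$v$. The block therefore has at most $\theta+dK\theta=e$ frozen bits.
Overwrite its other bits with those of $E(a(v))$. This
establishes~(I1). Everything that (I2) guaranteed remains true: no
heavy constraint reads this block, and the closures of the light ones
read only frozen bits. If $x$ is a block bit, we are done.

Otherwise $x$ is in the group of a constraint $C$. The scope of $C$ is
now held in $\Psi$, so $a$ satisfies $C$. Compute the private bits
that Lemma~\ref{tests}(b) gives for the exact codewords, and write
them in all unfrozen private positions of $C$. At most
$\theta+K\theta\le e$ private bits are frozen. The bits read by the
tests of $C$ now differ in at most $(d+1)e$ places from an assignment
passing all of them. Hence at most $K(d+1)e\le r$ tests fail.

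For $\tau\in\cl(B_C)$, the constraint $[\tau]$ still holds, as none of
its variables has changed. By Lemma~\ref{closure}(c), each of the
other failing tests can be named by its own waiver outside
$B_C\cup\Gamma(\cl(B_C))$. After this, $[\tau]$ holds for all tests of
$C$, as (I2) requires.
\end{proof}

We now define the formula $F(\G,N)$. Take $\Psi'$ for
$\Psi=\Psi(\G,N)$. Represent each waiver by a constant number of bits,
through a map onto its domain. Compute each constraint $[\tau]$ by a
circuit of constant size and fan-in two. Introduce a variable for each
gate, the clauses defining it, and a unit clause asserting the output.
The result is a sparse 3-CNF with $N\le n=O(NM)$. It is built in time
polynomial in $N$ and in the size of $\G$.

\begin{lemma}
\label{formula}
There are an absolute constant $c_0>0$ and a number $b$, polynomial in
the size of $\G$ and independent of $N$, such that $F=F(\G,N)$ has the
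following properties.
\begin{enumerate}
\item[(a)] If $N<2^{|z|}$, then $F$ is unsatisfiable.
\item[(b)] If $p_0$ has finite rank $t$, then $F$ has a backtracking
tree of depth at most $(t+1)b$.
\item[(c)] An adversary for $F$ of capacity at least $c_0n$ can be
derived from that of Lemma~\ref{outer}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_v$ be the set of clauses that come from $C_v$. Let $X_v$
consist of their variables and of the blocks of $\Gamma^+(v)$. Then
$|X_v|=O(M)$; let $b$ be a polynomial bound on this number. By
Lemma~\ref{waivers}, an assignment to $X_v$ that satisfies $F_v$
decodes to labels that satisfy $C_v$. This proves~(a).

For (b), query all of $X_1$. Unless a clause is falsified, vertex~1
has label $p_0$ and $C_1$ holds. Suppose that $X_v$ has been queried,
that $C_v$ holds, and that the label of $v$ is winning. This label is
not accepting, and $C_v$ provides a neighbor $u$ whose label has
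smaller rank. Query the remaining variables of $X_u$, and continue
from $u$. A clause is falsified after at most $t+1$ sets have been
queried.

For (c), compute the assignment of $F$ from that of the adversary for
$\Psi'$, using a fixed representation of each waiver value and
evaluating the gates. For each held variable of $F$, keep held in
$\Psi'$ the variable it represents, if any, and the scopes of all
constraints whose clauses mention it. This costs $O(1)$ variables. It
fixes the value of the held variable and satisfies all clauses
containing it. The capacity is therefore $\Omega(MN)=\Omega(n)$. All
constants are absolute, because the degree of $\Psi(\G,N)$ is.
\end{proof}

\begin{theorem}
\label{main}
There is a constant $c>0$ such that, for every $\eps$, the problem
$\mathrm{GTS}(2^{n^\eps},2^{cn})$ is PSPACE-complete on sparse 3-CNFs,
for both backtracking and DPLL. Hardness holds even if the negative
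instances must have no resolution refutation of size less than
$2^{cn}$.
\end{theorem}

\begin{proof}
Let $A$ be in PSPACE, and let $\G$ be the game of an input $z$. Let
$t$ be the polynomial bound on the rank of a winning $p_0$, and let
$h=(t+1)b$. Choose a power of two $N$, polynomial in $|z|$, with
$h+1\le N^\eps$. The formula $F(\G,N)$ is unsatisfiable by
Lemma~\ref{formula}(a).

If $z\in A$, it has a backtracking tree of size at most
$2^h\le2^{n^\eps}$, and a DPLL tree that is no larger. If $z\notin A$,
a safe policy gives an adversary of capacity at least $c_0n$ that
never resigns. By Lemma~\ref{walk} and (R3), all refutations have size
$2^{\Omega(n)}$. By (R1) and Lemma~\ref{expand}, so do all
backtracking and DPLL trees. The implied constant depends only on
$c_0$.
\end{proof}

We next apply the gap to a single choice.

\begin{theorem}
\label{loss}
For both backtracking and DPLL, it is PSPACE-hard to distinguish a
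variable of loss~1 from a variable of loss~2. It is also PSPACE-hard
to find a variable of loss less than~2.
\end{theorem}

\begin{proof}
Apply the last reduction to $A$ and to its complement, on the same
input $z$. Use a common depth bound $h$ and a common $N$ with
$cN>2h+1$. Call the formulae $F_1$ and $F_2$, on disjoint variables.
Obtain $H_i$ from $F_i$ by replacing every variable with the exclusive
or of two new ones and expanding into clauses. This at most doubles
the depth of a tree. After any one variable is fixed, $H_i$ still has
$F_i$ as a restriction, up to the names and signs of the variables.
With a new variable $x$, let
\[
H_1'=(x\vee H_1)\cup(\neg x\vee H_1),\qquad G=H_1'\cup H_2.
\]
In a tree of $H_1'$, every path queries $x$, and each value of $x$
leaves a tree of $H_1$. Hence $L(H_1')=2L(H_1)$.

One of the two parts of $G$ has a tree of size at most $2^{2h+1}$. The
other, which we call the hard part, requires size $2^{cN}$ even after
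one variable is fixed. By~(\ref{union}), every variable of the hard
part has loss exactly~2. If $z\notin A$, then $x$ is such a variable.
If $z\in A$, then $L(G)=2L(H_1)$ and $x$ has loss~1. Moreover, any
variable of loss less than~2 lies in the easy part, and so reveals
whether $z\in A$.

For DPLL we use the translation of \cite[Lemma~1]{Lib06}. Give each
variable a twin, add two clauses making them equivalent, and replace
each original literal by its disjunction with the twin literal.
Simplification then does nothing but assign the twin of the branching
variable. So DPLL on the new formula behaves as backtracking on $G$,
and the losses are the same.
\end{proof}

\section{Branching Rules}
\label{rules}

We now raise the lower bound to almost the size of a truth table. The
method is to let the adversary answer almost all requests at random,
as in the lower bounds of~\cite{PI00,BI13,BT17}. The encoding is
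modeled on the distance amplification of~\cite{ABNNR92}.

\begin{lemma}
\label{coins}
For every $\lambda\in(0,1/3)$ there is a $k$ with the following
property. A formula $F=F(\G,N)$ with $n_0$ variables can be
transformed in polynomial time into a sparse $k$-CNF $F^*$ with
$n\ge n_0$ variables, so that:
\begin{enumerate}
\item[(a)] A backtracking tree of depth $h$ for $F$ gives one of depth
at most $kh$ for $F^*$.
\item[(b)] From an adversary for $F$ of capacity at least $c_0n_0$,
one can derive a randomized adversary for $F^*$ of capacity
$w=\lfloor(1-2\lambda)n\rfloor$.
\item[(c)] Suppose that the requests are chosen adaptively and never
ask to hold the same variable twice. For any fixed assignment $\alpha$
to $w$ variables, the probability that all of them are requested and
receive their values in $\alpha$ is at most $2\cdot2^{-(1-3\lambda)n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
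Take a bipartite multigraph with $n_0$ vertices on each side, regular
of constant degree $g$, in which every set of at least $c_0n_0$ left
vertices has more than $(1-\lambda)n_0$ neighbors. By the expander
mixing lemma, the double cover of a constant power of an explicit
expander has this property~\cite{HLW06}.

The left vertices are the variables of $F$. Each right vertex is a
\emph{cell} of $\ell=\lceil2^g/\lambda\rceil$ new variables, so
$n=\ell n_0$. The number of true variables in a cell, taken modulo
$2^g$ and written in binary, gives one bit to each edge at the cell. A
variable of $F$ is represented by the exclusive or of the bits on its
edges. Each clause of $F$ thus depends on at most $3g$ cells. For each
assignment to all variables of these cells that falsifies it, put in
$F^*$ the clause excluding that assignment. With $k=3g\ell$,
part~(a) follows by querying whole cells.

Call a cell \emph{closed} if fewer than $2^g$ of its variables are not
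held. A closed cell has more than $(1-\lambda)\ell$ held variables. If
$|Q|\le w$, at most $(1-\lambda)n_0$ cells are closed, and so fewer
than $c_0n_0$ variables of $F$ have all their cells closed. The old
adversary holds exactly these variables, and we keep their represented
values equal to its values. This satisfies every clause of $F^*$ whose
variables are all held.

Releases preserve this invariant. To hold $x$, we change only the cell
of $x$. If the cell is already closed, nothing changes. If it is not
closed even after the request, $x$ is set by a fair coin. If it
becomes closed, ask the old adversary to hold the variables whose last
cell is now closing. Before the request, $2^g$ variables of the cell
were not held, so they can be set to produce any residue. Choose one
that gives the right values to the newly held variables of $F$. This
is possible because distinct variables use distinct edges. No
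previously held variable of $F$ has an edge to a cell that was not
closed. This proves~(b).

An answer is not a coin only if, after it, more than $\ell-2^g$
variables of its cell are held. Without repeated requests, this
happens at most $2^g\le\lambda\ell$ times per cell, and at most
$\lambda n$ times in all. The event in (c) therefore requires that at
least $w-\lambda n$ coins are tossed for variables of $\alpha$, and
that the first $\lceil w-\lambda n\rceil$ of them agree with $\alpha$.
Its probability is at most
$2^{-(w-\lambda n)}\le2\cdot2^{-(1-3\lambda)n}$.
\end{proof}

Given $\eta$, let $k(\eta)$ be the width provided by this lemma for
$\lambda=\eta/4$. Run the adversary down a backtracking tree of $F^*$
of size $S$, holding each queried variable, for $w$ steps. It cannot
reach a leaf. So, unless it resigns, it arrives at one of the at most
$S$ nodes of depth $w$. By Lemma~\ref{coins}(c),
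\begin{equation}
\label{survive}
\Pr[\text{the adversary does not resign}]
\le 2S\cdot2^{-(1-3\eta/4)n}.
\end{equation}

\begin{theorem}
\label{strong}
For all $\eta$ and $\eps$, the problem
$\mathrm{GTS}(2^{n^\eps},2^{(1-\eta)n})$ is PSPACE-complete on sparse
$k(\eta)$-CNFs, for both backtracking and DPLL.
\end{theorem}

\begin{proof}
Proceed as in Theorem~\ref{main}, with $kh+1\le N^\eps$, and output
$F^*$. By Lemma~\ref{coins}(a), it is unsatisfiable, and it has a tree
of size at most $2^{n^\eps}$ if $z\in A$. If $z\notin A$, a safe
policy makes the left side of~(\ref{survive}) equal to~1. Hence
$L(F^*)\ge\frac12\,2^{(1-3\eta/4)n}$. This exceeds
$(n+1)2^{(1-\eta)n}$ for large $n$, so Lemma~\ref{expand} gives the
bound for DPLL as well.
\end{proof}

This theorem does not yet show that a good rule is hard to compute,
since the tree built by the rule is too large to be inspected. We will
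instead run the adversary along one path of it. This needs a policy
that is efficient and almost safe, which interactive proofs provide.

\begin{theorem}
\label{rule}
Fix $\eta$ and $\eps$. Let $R$ be a branching rule that builds a DPLL
tree of size at most $2^{(1-\eta)n}$ for every sufficiently large
$k(\eta)$-CNF having a DPLL tree of size at most $2^{n^\eps}$. Then
$\mathrm{PSPACE}\subseteq\mathrm{BPP}^R$.
\end{theorem}

\begin{proof}
Every language $A$ in PSPACE has a public-coin interactive proof with
perfect completeness~\cite{Sha92}. Let $j_0$ be the number of verifier
messages on input $z$. Parallel repetition
\cite[Appendix~C]{Gol99} makes the soundness error smaller than
$2^{-|z|j_0}$ without changing $j_0$.

View the protocol as a game $\G$ on partial transcripts, preceded by
the dummy moves. The bits of the prover are existential moves, and
those of the verifier are universal moves. Use the following policy.
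When first consulted at the start of a verifier message, it draws the
whole message uniformly at random, and it follows that message in all
later calls for this transcript.

The algorithm builds $F^*$ from $\G$ as in Theorem~\ref{strong}. It
runs the adversary for $w$ steps down the expansion of the tree built
by $R$, and accepts if and only if the adversary resigns. By
Lemmas~\ref{expand}, \ref{outer}, \ref{formula} and~\ref{coins}, this
takes polynomial time with oracle~$R$.

If $z\in A$, perfect completeness makes $p_0$ winning, with polynomial
rank. Then $F^*$ has a tree of size at most $2^{n^\eps}$, so the
expansion of the tree of $R$ has size at most $(n+1)2^{(1-\eta)n}$.
By~(\ref{survive}), the algorithm rejects with probability at most
$2(n+1)2^{-\eta n/4}$.

For $z\notin A$ we use the idea of round-by-round
soundness~\cite{CCH19}. Consider a transcript of complete messages,
with $j$ verifier messages still to come. Call it \emph{hopeless} if
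no prover can continue it to acceptance with probability $2^{-|z|j}$
or more. The empty transcript is hopeless, and messages of the prover
preserve this property. By Markov's inequality, a random verifier
message destroys it with probability at most $2^{-|z|}$. The policy
draws only polynomially many messages. Except with probability
$|z|^{O(1)}2^{-|z|}$, all generated transcripts of complete messages
are therefore hopeless. A finished hopeless transcript is rejecting,
so in this event the adversary does not resign.
\end{proof}

\begin{corollary}
No rule as in Theorem~\ref{rule} runs in polynomial time unless
$\mathrm{PSPACE}=\mathrm{BPP}$. None runs in polynomial time with an
oracle in the polynomial hierarchy unless $\mathrm{PSPACE}=\mathrm{PH}$.
\end{corollary}

\section{Regular and General Resolution}
\label{resolution}

The formulae built so far also give gaps for regular resolution.

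\begin{theorem}
\label{regular}
For regular resolution, $\mathrm{GRS}(2^{n^\eps},2^{cn})$ is
PSPACE-hard on sparse 3-CNFs, and
$\mathrm{GRS}(2^{n^\eps},2^{(1-\eta)n})$ is PSPACE-hard on sparse
$k(\eta)$-CNFs.
\end{theorem}

\begin{proof}
The positive instances in Theorems~\ref{main} and~\ref{strong} have
trees of depth at most $n^\eps-1$, so (R1) gives the upper bounds. The
first lower bound is part of Theorem~\ref{main}.

For the second, run the walk of Lemma~\ref{walk} on a regular
refutation of $F^*$, against the adversary of Lemma~\ref{coins} with a
safe policy. By regularity, no variable is requested twice. The walk
ends at a falsified clause with exactly $w$ literals. By
Lemma~\ref{coins}(c), each given clause is the end point with
probability at most $2\cdot2^{-(1-3\eta/4)n}$. So, for large $n$, the
refutation has more than $2^{(1-\eta)n}$ clauses.
\end{proof}

General resolution can return to the same variables, and can therefore
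follow plays of exponential length. This raises the complexity of the
gap problem.

\begin{theorem}
\label{general}
For general resolution and every $\eps$, the problem
$\mathrm{GRS}(2^{n^\eps},2^{cn})$ is EXP-complete on sparse 3-CNFs. So
is distinguishing width at most $n^\eps$ from width at least $c_0n$.
In particular, neither problem can be solved in polynomial time.
\end{theorem}

\begin{proof}
Whether a refutation of a given width exists can be decided in
exponential time, by deriving all clauses of at most that width. By
(R3), size $2^{n^\eps}$ implies width $O(n^{(1+\eps)/2})$. Conversely,
there are only $2^{o(n)}$ clauses of this width, so such a refutation
rules out the negative case for large $n$. Both problems are thus in
EXP.

Let $A$ be in EXP, and let $\G$ be the game of an input $z$. Choose a
power of two $N$, polynomial in $|z|$, with $N3^b\le2^{N^\eps}$, and
output $F(\G,N)$. If $z\notin A$, the lower bounds on width and size
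follow as in Theorem~\ref{main}, where the length of the plays was not
used.

Suppose that $z\in A$, and let $F_v$ and $X_v$ be as in the proof of
Lemma~\ref{formula}. Call a derivation \emph{local} if each of its
clauses has all its variables in some $X_v$. We claim that, for every
$v$ and every assignment $\alpha$ to the block of $v$ that decodes to
a winning position $p$, some clause falsified by $\alpha$ has a local
derivation.

Use induction on the rank of $p$. Take $F_v$ together with the clauses
already obtained for the blocks of $\Gamma(v)$ and the positions of
smaller rank. No extension of $\alpha$ satisfies all of them. Indeed,
its decoded labels would satisfy $C_v$, so $p$ would not be accepting
and some neighbor would have a label of smaller rank. All these
clauses are over $X_v$, so (R2) proves the claim.

The clauses obtained for $v=1$ and $p=p_0$ contradict $F_1$. One more
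use of (R2) gives a local refutation. Its width is at most
$b\le n^\eps$, and it has at most $N3^b\le2^{n^\eps}$ distinct
clauses. The last assertion follows from the time hierarchy theorem.
\end{proof}

\section{Conclusions}
\label{conclusions}

The difficulty of optimal branching does not come from the demand for
optimality. Estimating the optimal tree size is PSPACE-hard even when
the two alternatives are $2^{n^\eps}$ and $2^{(1-\eta)n}$, and so,
under randomized reductions, is branching well enough to tell them
apart. The exact problems of~\cite{Lib06} on tree size and branching
variables are PSPACE-complete as special cases of
Theorems~\ref{main} and~\ref{loss}. No conjecture and no restriction
on branching is needed.

Little room is left at either end of the gap. If a tree of size $S$
exists, a tree can be found in time $n^{O(\log S)}$, up to a
polynomial in the length of the formula~\cite{BP96}. Hardness with
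$2^{n^{o(1)}}$ in place of $2^{n^\eps}$ would therefore put PSPACE in
time $2^{n^\delta}$ for every $\delta>0$. At the other end, every
unsatisfiable $k$-CNF has a tree of size $2^{(1-\Omega(1/k))n}$
(see~\cite{BT17}), so the width in Theorem~\ref{strong} must grow as
$\eta$ tends to zero.

We turn to related work. The NP-hardness results of
\cite{ABMP01,AM20,dRG21} have positive instances with proofs of
polynomial size. They are stronger than ours in this respect, which
also keeps the corresponding problems in NP. Our system $\Psi(\G,N)$
adapts the refutation statements of~\cite{AM20} to games, and the walk
in Lemma~\ref{formula}(b) is the analogue of an upper bound of
Pudl\'ak~\cite{Pud03}. Placing such statements on an expander of
bounded degree is due to de~Rezende~\cite{dR21}. Cavalar et
al.~\cite{CRGS26} use that device to obtain a gap between depth and
width, by a subexponential reduction from satisfiability.

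Hardness for larger classes was known for the exact values of other
measures. Resolution depth~\cite{Cha13} and regular width~\cite{Ber12}
are PSPACE-complete, and general width is EXP-complete~\cite{Ber12}.
Theorem~\ref{general} extends the last result to the gap between
$n^\eps$ and $\Omega(n)$. For branch-and-bound trees of binary
programs, Gl\"aser and Pfetsch~\cite{GP22} show that the optimal size
is \#P-hard to compute, and cannot be approximated within
$2^{(1/2-\eps)n}$ in polynomial time unless $\mathrm{P}=\mathrm{NP}$.

Three questions remain open here. First, for regular resolution the
gap problem is PSPACE-hard and belongs to NEXP, but we have not
determined its complexity. The membership argument of
Theorem~\ref{general} fails, because (R3) does not hold for regular
proofs~\cite{Urq12}. Second, for general resolution we reach $2^{cn}$
but not $2^{(1-\eta)n}$. Third, our width $k(\eta)$ is exponential in
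a power of $1/\eta$, and we do not know whether Theorem~\ref{strong}
holds with width $O(1/\eta)$.

\end{document}
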